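\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\tw}{\mathrm{tw}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tO}{\widetilde O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}

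\title{The tower height of two-color hypergraph Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brada\v{c}, Fox and Sudakov proved that for fixed $k\ge3$ and $q\ge2$, the $q$-color Ramsey number of a $k$-uniform hypergraph with $m$ edges is at most $\tw_k(O(\sqrt m))$, where $\tw$ is the tower function, and that this is tight for $q\ge4$. We show that for two colors almost a whole exponential can be saved: the Ramsey number is at most $\tw_k(O(\log^3m))$. This is best possible up to the power of the logarithm. It follows from a new bound for cliques, namely that the two-color Ramsey number of the complete $3$-uniform hypergraph on $n$ vertices is at most $2^{2^{O(\log^3n)}}$. This disproves a conjecture of Erd\H{o}s, Hajnal and Rado from 1965.
\end{abstract}

\section{Introduction}

The $q$-color Ramsey number $r_k(H;q)$ of a $k$-uniform hypergraph $H$ is the least $N$ for which every $q$-coloring of the $k$-subsets of an $N$-set has a monochromatic copy of $H$. We write $r_k(n;q)$ when $H$ is a clique on $n$ vertices, and $r_3(s,n)$ for the least $N$ which forces a red clique on $s$ vertices or a blue clique on $n$ vertices in every red-blue coloring of triples. Let $\tw_1(x)=x$ and $\tw_{k+1}(x)=2^{\tw_k(x)}$.

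In 1952, Erd\H{o}s and Rado \cite{ER} proved that $r_k(n;q)\le\tw_k(O(n))$. For four or more colors, the stepping-up lemma of Erd\H{o}s and Hajnal (see \cite{GRS}) gives a matching lower bound. For two colors and $k\ge3$ it gives only $r_k(n;2)\ge\tw_{k-1}(\Omega(n^2))$. The gap of one exponential would be closed in every uniformity by the following conjecture, for which Erd\H{o}s offered \$500.

\begin{conjecture}[Erd\H{o}s, Hajnal, Rado \cite{EHR}]\label{conj}
There is $c>0$ such that $r_3(n;2)\ge2^{2^{cn}}$ for all large $n$.
\end{conjecture}

Conlon, Fox and Sudakov \cite{CFS10} showed that $r_3(n;2)\le2^{2^{(2+o(1))n}}$, and that $r_3(s,n)\le2^{O(n^{s-2}\log n)}$ for fixed $s$. The tower height has remained undetermined; see \cite{GHMS} for a recent statement of the known bounds.

The same gap appears when a hypergraph is measured by its number of edges, a question which goes back to Erd\H{o}s and Graham \cite{EG}. A graph with $m$ edges and no isolated vertices has Ramsey number at most $2^{O(\sqrt m)}$. This is due to Sudakov \cite{S} for two colors and to Dragani\'c and Sudakov \cite{DS} for any fixed number of colors. For $k\ge3$, following earlier work in \cite{CFS09}, Brada\v{c}, Fox and Sudakov \cite{BFS} proved the bound $\tw_k(O(\sqrt m))$ for all $q\ge2$ and showed that it is attained when $q\ge4$. We prove that with two colors the answer is far smaller.

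\begin{theorem}\label{thm:edges}
For every $k\ge3$ there is a constant $C_k$ such that every $k$-uniform hypergraph $H$ with $m\ge2$ edges and no isolated vertices satisfies $r_k(H;2)\le\tw_k(C_k\log^3m)$.
\end{theorem}

A clique on $\Theta(m^{1/k})$ vertices shows that $\log^3m$ cannot be replaced by $o(\log m)$. Theorem~\ref{thm:edges} follows from the next result, which disproves Conjecture~\ref{conj}. For large fixed $s$ it also lowers the exponent $s-2$ in the off-diagonal bound to $O(\log^2s)$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that $r_3(s,n)\le2^{n^{C\log^2s}}$ for all $s,n\ge3$. In particular, $r_3(n;2)\le2^{2^{O(\log^3n)}}$.
\end{theorem}

Section~\ref{sec:count} contains the counting lemmas we need. In Section~\ref{sec:main} we prove both theorems, apart from one lemma whose proof takes up Section~\ref{sec:ext}. Logarithms are natural, probability spaces are finite and $x_+=\max(x,0)$. Inequalities between measures are meant pointwise.

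\section{Counting in spread hypergraphs}\label{sec:count}

We will show that a weighted hypergraph with no density increment contains about the expected number of cliques. This principle comes from the work of Kelley and Meka \cite{KM}. For graphs it was developed by Kelley, Lovett and Meka \cite{KLM} and by Filmus, Hatami, Hosseini and Kelman \cite{FHHK}, and Lemma~\ref{lem:nbhd} is a variant of their results. We need a version for triples lying on top of sparse graphs, with losses polynomial in the size of the clique.

\begin{defn}
A function $g\ge0$ on a product $X\times Y$ of probability spaces is \emph{$(\xi,w)$-spread} if $\E[g(x,y)u(x)v(y)]\le(1+\xi)\E u\,\E v+e^{-w}$ for all $[0,1]$-valued $u$ and $v$.
\end{defn}

Let $\psi$ be a product of nonnegative functions of $x$, $y$ and further independent variables, in which no factor depends on both $x$ and $y$. If the product of the maxima of the factors is at most $e^K$, then fixing the further variables gives
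\begin{equation}\label{eq:delete}
\E[g\psi]\le(1+\xi)\E\psi+e^{K-w}.
\end{equation}
We refer to this as \emph{deleting} $g$.

Lower bounds will come from upper bounds by a reflection. Let
\[
v(F)=\tfrac12(\sqrt3,F),\qquad \mathsf O=\tfrac12\begin{pmatrix}1&\sqrt3\\ \sqrt3&-1\end{pmatrix},\qquad h(F,F')=\langle v(F),\mathsf Ov(F')\rangle=\frac{3+3F+3F'-FF'}8 .
\]
The matrix $\mathsf O$ is orthogonal and $\langle v(F),v(F')\rangle=(3+FF')/4$. Hence, for independent $z,z'$ and nonnegative functions $\sigma,F_j$ of $z$ and $\sigma',F'_j$ of $z'$,
\begin{equation}\label{eq:reflect}
\E\Big[\sigma\sigma'\prod_jh(F_j,F_j')\Big]\le\frac{\Sigma+\Sigma'}2,\quad\text{where }\ \Sigma=\E_{z_1,z_2}\Big[\sigma(z_1)\sigma(z_2)\prod_j\frac{3+F_j(z_1)F_j(z_2)}4\Big].
\end{equation}
Here $z_1,z_2$ are independent copies of $z$, and $\Sigma'$ is defined in the same way from $z'$. Indeed, $\Sigma$ and $\Sigma'$ are the squared norms of $\E[\sigma\bigotimes_jv(F_j)]$ and $\E[\sigma'\bigotimes_j\mathsf Ov(F'_j)]$, and the left side is the inner product of these vectors.

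\begin{lemma}\label{lem:nbhd}
Let $K,p\ge1$, $0<\xi\le1/k$ and $w\ge12kKp/\xi$. Let $g_i\colon X_i\times Y\to[0,e^K]$ be $(\xi,w)$-spread for $i\in[k]$. Then all $(x_1,\dots,x_k)$ outside a set of measure $2ke^{-p}$ satisfy
\[
1-\E_y\prod_ig_i(x_i,y)\le O(k^4\xi)+3k^2\sum_i\big(1-\E_yg_i(x_i,y)\big)_+.
\]
\end{lemma}

\begin{proof}
Let $P$ be the least even integer with $P\ge p/\xi$. For $I\subseteq[k]$ put $F_I=\prod_{i\in I}g_i(x_i,y)$ and $\eta_I=1-\E_yF_I$. Given disjoint $I,I'$, expand $\E(\E_yh(F_I,F_{I'}))^P$ using independent copies $y_1,\dots,y_P$, and apply \eqref{eq:reflect} with these fixed. The resulting bound is a convex combination of expectations of products of at most $2kP$ spread functions on distinct pairs of variables. Deleting them one by one shows that it is at most $2(1+\xi)^{2kP}$.

By Markov's inequality, $\E_yh(F_I,F_{I'})\le(1+\xi)^{2k}e^\xi$ outside a set of measure $2e^{-p}$. This rearranges to $\eta_{I\cup I'}\le3\eta_I+3\eta_{I'}+O(k\xi)$. Apply it at every internal node of a binary tree of depth $\lceil\log_2k\rceil$ with leaves $1,\dots,k$.
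\end{proof}

A \emph{complex} has a probability space for each of its vertices, nonnegative weights $g_e$ on some pairs of vertices, and nonnegative weights $f_\tau$ on some triples all of whose pairs are weighted. Each weight is a function of the corresponding variables. We write $G$ for the product of all weights, $G_S$ for the product of those inside a vertex set $S$, and $\Delta_\tau=\prod_{e\subset\tau}g_e$. A \emph{cylinder} in a box $B=B_1\times B_2\times B_3$ is a subset of $B$ defined by imposing a condition on each of the three pairs of coordinates.

\begin{defn}
Let $T$ be a large even integer. A complex is \emph{regular} if every $g_e$ is at most $e^{T^{26}}$ and is $(T^{-200},T^{300})$-spread, every $f_\tau$ is at most $e^{T^3}$, and for every cylinder $C$ in a box $B$,
\begin{equation}\label{eq:triple}
\E[f_\tau\Delta_\tau\one_C]\le(1+1/T)\,\E[\Delta_\tau\one_C]+e^{-T^{18}}\,\mathbb P[B]+e^{-T^{300}}.
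\end{equation}
\end{defn}

By multilinearity, \eqref{eq:triple} still holds when the six indicator functions defining $B$ and $C$ are replaced by $[0,1]$-valued functions.

\begin{lemma}\label{lem:count}
Consider a regular complex with $k$ vertices and $m$ weights.
\begin{enumerate}
\item[(a)] If $k\le T^{14.5}$, then $\E G\le(1+2/T)^m$.
\item[(b)] If $k\le T^{1/4}$ and $\psi$ is a $[0,1]$-valued function of the variables in $S$, then \[\E[G\psi]\le(1+2k^3/T)\E[G_S\psi]+e^{-T^{17}}.\]
\item[(c)] Suppose that $k\le T^{1/4}$, all pairs are weighted, and all $\E g_e$ and $\E[f_\tau\Delta_\tau]$ are at least $1-\eta$, where $\eta\ge0$. Then $\E G\ge1-O(k^C(\eta+1/T))$ for an absolute constant $C$. If no triple is weighted, then $1/T$ can be replaced by $T^{-200}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a weighted triple $\tau\not\subseteq S$ and fix the variables outside it. Apart from $f_\tau\Delta_\tau$, every factor of $G\psi$ now depends on at most two variables. Those depending on exactly two, together with $\psi$, have product of maxima at most $e^{3kT^3}$. The product of all maxima is at most $e^{T^{70}}$. So \eqref{eq:triple} gives
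\[
\E[G\psi]\le(1+1/T)\E[G'\psi]+e^{-T^{18}/2}(\E G''+1),
\]
where $G'$ omits $f_\tau$ and $G''$ omits every weight containing a pair of $\tau$. Both belong to regular complexes with fewer weights. By \eqref{eq:delete}, a bound of the same form holds for omitting a pair $e\not\subseteq S$ which lies in no weighted triple. Now (a) follows by induction on $m$, with $S=\emptyset$. Then (b) follows by omitting first the triples and then the pairs which are not inside $S$.

For (c), let $Z(\cT)$ be the value of $\E G$ when all pairs but only the triples in $\cT$ are kept. First let $|\cT|\le1$. Start with the triple in $\cT$, or with one vertex if $\cT=\emptyset$, and add the other vertices one at a time. At each step use Lemma~\ref{lem:nbhd} with $p=T^{28}$. The product of the earlier weights is at most $e^{T^{27}}$, so the exceptional set is negligible. Spreadness gives $\E_x(\E_yg_e-1)_+\le2T^{-200}$, and hence $\E_x(1-\E_yg_e)_+\le\eta+2T^{-200}$. By (b), inserting the earlier weights costs at most a factor $2$ and an additive $e^{-T^{17}}$. Thus $Z(\cT)\ge1-O(k^5(\eta+T^{-200}))$.

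Now let $|\cT|\ge2$. Partition the vertices into four parts, with variables $x,y,z,z'$. Let $\cF$ consist of the triples of $\cT$ with one vertex in each of the parts $x,y,z$, and define $\cF'$ in the same way for $x,y,z'$. For any two distinct triples, some assignment of their vertices puts the first in $\cF$ and the second in $\cF'$. So a random partition has $\E|\cF||\cF'|\ge4^{-6}|\cT|^2/2$, and we may fix one with $|\cF|,|\cF'|\ge2^{-13}|\cT|$. We claim that
\begin{equation}\label{eq:recursion}
3Z(\cT\setminus(\cF\cup\cF'))+3Z(\cT\setminus\cF)+3Z(\cT\setminus\cF')-Z(\cT)\le8+O(k^3/T).
\end{equation}
This bounds $(1-Z(\cT))_+$ by $O(k^3/T)$ plus nine times the largest such quantity for sets of size at most $(1-2^{-13})|\cT|$. Iterating $O(\log k)$ times proves (c).

To prove \eqref{eq:recursion}, write the product of the weights as $R\cdot\alpha U\cdot\beta U'\cdot HFF'$. Here $R$ collects the weights involving only $z,z'$. The pair weights and triple weights involving $x$ but not $y$ form $\alpha$ and $U$, respectively, and those involving $y$ but not $x$ form $\beta$ and $U'$. The products over $\cF$ and $\cF'$ are $F$ and $F'$. What remains is $H$, which depends only on $x,y$. With $K=H\,h(F,F')$, the left side of \eqref{eq:recursion} equals $8\,\E[R\alpha U\beta U'K]$.

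Put $P=T^{14}$. For fixed $z,z'$, let $Y=\E_x[\alpha U]\,\E_y[\beta U']$ and
\[
\Gamma=\E_{x_1,\dots,x_P,y_1,\dots,y_P}\prod_i\alpha(x_i)\prod_j\beta(y_j)\prod_{i,j}K(x_i,y_j).
\]
As $P$ is even, $\Gamma\ge0$. Apply H\"older's inequality in $x$ with respect to the measure $\alpha$, expand the $P$th power, and apply it again in $(y_1,\dots,y_P)$ with respect to $\beta^{\otimes P}$. This gives
\[
\E_{x,y}[\alpha U\beta U'K]\le(\max U\max U')^{1/P}\,Y^{1-1/P}\,\Gamma^{1/P^2}.
\]
A third application, in $(z,z')$, gives
\[
\E\big[RY^{1-1/P}\Gamma^{1/P^2}\big]\le(\E[RY])^{1-1/P}(\E R)^{1/P-1/P^2}(\max R\cdot\E\Gamma)^{1/P^2}.
\]
The bounds on the weights and part (a) show that each of $(\max U\max U')^{1/P}$, $(\max R)^{1/P^2}$, $\E[RY]$ and $\E R$ is at most $1+O(k^3/T)$. No factor of $\alpha$ or $\beta$ involves both $z$ and $z'$, so we may apply \eqref{eq:reflect} to $\E\Gamma$ with the $x_i,y_j$ fixed. This bounds $\E\Gamma$ by a convex combination of total weights of regular complexes with at most $2Pk$ vertices and $O(P^2k^3)$ weights. By (a), $(\E\Gamma)^{1/P^2}\le1+O(k^3/T)$, and \eqref{eq:recursion} follows.
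\end{proof}

\section{Proof of Theorems~\ref{thm:edges} and~\ref{thm:main}}\label{sec:main}

\subsection{Setup}

Fix $n\ge3$ and a red-blue coloring of the triples of a finite set $V$ with no blue clique on $n$ vertices. A \emph{$q$-labeling} assigns labels from $[q]$ to some of the $2$-subsets of $V$. An $s$-tuple of distinct vertices is \emph{good} if all its pairs carry the same label and all its triples are red. Given a distribution $\pi$ on $V$, a labeling is \emph{$(\theta,W)$-dense for $\pi$} if for every distribution $\nu\le e^W\pi$, two independent samples from $\nu$ form a labeled pair with probability at least $\theta$.

We call $W\ge1$ \emph{sufficient for $(s,q,\theta)$} if, for every $\pi$ and every $q$-labeling which is $(\theta,W)$-dense for $\pi$, the good $s$-tuples have $\pi^s$-measure at least $e^{-W}$. Any larger value is then sufficient too. Our main task is to show that $s$ can be doubled at a polynomial cost.

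\begin{proposition}\label{prop:double}
There is an absolute constant $C$ with the following property. Let $s\ge2$, $q\ge1$, $0<\theta\le1$ and $d=100nqs/\theta$. If $W$ is sufficient for $(s,qn,\theta/2)$, then $d^CW$ is sufficient for $(2s,q,\theta)$.
\end{proposition}

Both theorems follow quickly from this.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $j=\lceil\log_2s\rceil$. Taking $\nu=\pi$ shows that $j$ is sufficient for $(2,n^{j-1},2^{-j})$. Apply Proposition~\ref{prop:double} $j-1$ times, each time with $d\le n^{O(j)}$. We find that some $W\le n^{O(j^2)}$ is sufficient for $(2^j,1,1/2)$. If $|V|\ge2e^W$, then giving all pairs the same label is $(1/2,W)$-dense for the uniform distribution. So there is a red clique on $2^j\ge s$ vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edges}]
The recursion of Erd\H{o}s and Rado \cite{ER} gives $r_k(n;2)\le2^{r_{k-1}(n;2)^{k-1}}$ for $n\ge k\ge3$. By Theorem~\ref{thm:main} and induction on $k$, we get $r_k(n;2)\le\tw_k(O_k(\log^3n))$. Finally, $H$ has at most $km$ vertices.
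\end{proof}

For the rest of the proof fix $s,q,\theta,W,d$ as in the proposition. Let $T$ be an even integer in $[d^{C_0},2d^{C_0}]$, where $C_0$ is a large absolute constant, and set
\[
M=qn,\quad\gamma=d^{-6},\quad\lambda=T^{-21},\quad\xi=T^{-200},\quad w=T^{300}W,\quad\kappa=T^{-600}/W,\quad W'=T^{603}W.
\]
The notation $\tO(\cdot)$ hides a factor $(d\log T)^{O(1)}$ whose exponent does not depend on $C_0$. We choose $C_0$ so that every such factor is at most $T^{1/10}$. Suppose for a contradiction that some $q$-labeling is $(\theta,W')$-dense for $\pi$, while the good $2s$-tuples have measure less than $e^{-W'}$. We may assume that $\pi$ has full support.

We write $D(\mu\|Q)=\E_\mu\log(\mu/Q)$ for relative entropy, and use subscripts for marginals. A \emph{link} is a distribution $\rho$ on ordered pairs $(b,a)\in V^2$. Its transpose is $\rho^\top$ and its mutual information is $I(\rho)=D(\rho\|\rho_1\times\rho_2)$. Its density $g=\rho/(\rho_1\times\rho_2)$ is a function on $(V,\rho_1)\times(V,\rho_2)$. We put $g^*=\min(g,e^{T^{25}})$ and
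\[
\red_\rho(a,a')=\E_{b\sim\rho_1}\big[g^*(b,a)g^*(b,a')\one\{baa'\text{ is red}\}\big].
\]

\begin{defn}\label{def:blocked}
A link $\rho$ is \emph{$c$-blocked} if it is supported on pairs with label $c$, its density is $(\xi/T,4w)$-spread, $\E g^*\ge1-1/T$, and there is a distribution $\cA$ on good $s$-tuples $(a_1,\dots,a_s)$ with label $c$ such that for all $i\ne j$,
\[
\cA\le e^{TW}\rho_2^s,\qquad\cA\le e^{T^{602}W}\pi^s,\qquad\cA_i\le d\rho_2,\qquad\E_\cA\red_\rho(a_i,a_j)\ge1-\gamma.
\]
\end{defn}

The $c$-blocked links form a compact set. Indeed, the conditions are closed in $(\rho,\cA)$: the function $g^*$ is bounded, it is continuous in $\rho$ where the marginals are positive, and the other points have vanishing weight.

\subsection{Proof outline}

As in the Erd\H{o}s--Rado argument, we grow a blue clique one vertex at a time. Unlike there, we never fix its vertices, but keep a distribution on blue cliques with a distinguished vertex $x_0$. We would like to replace $x_0$ by two copies $a,a'$ such that all triples $x_laa'$ are blue. The counting lemma and the induction hypothesis will show that this can be done unless, for some $l$, the joint distribution of $(x_l,x_0)$ is a blocked link.

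A link cannot be blocked in both directions, since the two red $s$-cliques would join into a red $2s$-clique. This is where we use that there are only two colors. So each new link has a side on which we can continue. The difficulty is that later steps change the link, and may block the side we chose. We therefore choose the side by means of a symmetric game, in which two players take turns to block a link from their own ends. Whichever player wins, we use his strategy to unblock our end. This use of determinacy is inspired by the method of Marks \cite{M} in Borel combinatorics; see \cite{BCGGRV} for a finite version.

To keep the total cost polynomial we minimize an entropy potential. It charges most for constraints on triples, much less for constraints on pairs, and very little for constraints on single vertices. This makes its minimizers regular in the sense of Section~\ref{sec:count}. It also charges constraints involving $x_0$ more than the others, so that copying $x_0$ is cheap.

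\subsection{Formal proof}

\begin{lemma}\label{lem:glue}
There is no link $\rho$ such that both $\rho$ and $\rho^\top$ are $c$-blocked.
\end{lemma}

\begin{proof}
Otherwise, let $\cA$ and $\cB$ be the distributions given for $\rho$ and $\rho^\top$. Sample $A=(a_i)\sim\cA$ and $B=(b_j)\sim\cB$ independently. Put $F(B,a)=\prod_jg^*(b_j,a)$ and $G=\prod_iF(B,a_i)$.

We first show that $\E G\ge1/2$. Spreadness and $\E g^*\ge1-1/T$ imply $\E[g^*uv]\ge\E u\,\E v-2/T$ for all $[0,1]$-valued $u,v$. Taking $v=\cA_i/(d\rho_2)$ gives $\E_{b\sim\rho_1}(1-\E_{a\sim\cA_i}g^*(b,a))_+\le2d/T$. Apply Lemma~\ref{lem:nbhd} with $Y=(V,\cA_i)$ and $p=2TW$. Since $\cB\le e^{TW}\rho_1^s$ and $\cB_j\le d\rho_1$, we obtain $\E F(B,a_i)\ge1-\tO(1/T)$.

Deleting its $s$ factors shows that $F$ is $(\xi,w)$-spread on $(V^s,\cB)\times(V,\rho_2)$. In particular $\E_{a\sim\cA_i}(\E_BF-1)_+\le2d\xi$, and so $\E_{a\sim\cA_i}(1-\E_BF)_+=\tO(1/T)$. A second application of Lemma~\ref{lem:nbhd}, with $Y=(V^s,\cB)$, gives $\E G\ge1-\tO(1/T)\ge1/2$.

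Next consider a triple $b_ja_ia_{i'}$. Delete all factors of $G$ except the two inside it, and use $\cB_j\le d\rho_1$. This gives
\[
\E[G\one\{b_ja_ia_{i'}\text{ is blue}\}]\le2d\,\E_\cA\big[\E_{b\sim\rho_1}g^*(b,a_i)g^*(b,a_{i'})-\red_\rho(a_i,a_{i'})\big]+e^{-w}\le3d\gamma,
\]
since the first term in the bracket has mean at most $1+\xi$ by \eqref{eq:delete}. The same holds for the triples $a_ib_jb_{j'}$. There are at most $s^3$ triples of these two kinds, so $\E[G\one\{(A,B)\text{ is good}\}]\ge1/4$. Hence the good $2s$-tuples have measure at least $\frac14\exp(-s^2T^{25}-2T^{602}W)\ge e^{-W'}$, a contradiction.
\end{proof}

We now define the potential. We use coordinates $0,1,\dots,M$. Those in a set $J\subseteq[M]$ are \emph{live}, and the others in $[M]$ are \emph{idle}. Coordinate $0$ and the live coordinates take values in $V$, and an idle coordinate has a single possible value. Each $l\in J$ has a label $c_l$ and a \emph{price} $\phi_l$, which is a real function on some set of ordered pairs with label $c_l$. A tuple $x$ is \emph{legal} if $(x_l,x_0)$ is in the domain of $\phi_l$ for all $l\in J$ and, for every $c$, the vertex $x_0$ and the vertices $x_l$ with $c_l=c$ are distinct and form a blue clique. If a legal tuple exists, then $|J|\le q(n-2)$, so some coordinate is idle.

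A \emph{state} consists of a distribution $\mu$ on legal tuples and a list of distributions on all tuples, called \emph{references}. One reference is the product $\Pi$ of copies of $\pi$, and it has weight $\omega_\Pi=\kappa$. The others must have the form
\[
Q(x)=N_Q(x_S)\prod_{i\notin S}v_i(x_i)\prod_{e\in\cE}u_e(x_e),
\]
with nonnegative factors, where the functions $v_i$ and $u_e$ are \emph{shared by all references}. If $S=\emptyset$, then $N_Q$ is a constant. The list is as follows, with one reference $Q_e$ for each pair $e$ of coordinates.
\[
\begin{array}{c|ccccc}
Q&Q_1&Q_2&Q_3&Q_4&Q_e\\\hline
S&[M]&\emptyset&[M]&\emptyset&\emptyset\\
\cE&\text{pairs containing }0&\text{all pairs}&\emptyset&\emptyset&\{e\}\\
\text{weight }\omega_Q&1&1/T&\lambda&\lambda/T&\lambda/T^2
\end{array}
\]
The total weight $\omega$ is at most $2$. With $\|\cdot\|$ the Euclidean norm, the \emph{potential} of a state is
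\[
\Phi=\sum_Q\omega_QD(\mu\|Q)+\sum_{l\in J}\E_\mu\phi_l(x_l,x_0)-\|\mu\|^2.
\]
The last term serves only to make our process terminate. We consider only states of finite potential.

A state is \emph{optimal} if it minimizes $\Phi$ for the given $J$, labels and prices. The minimum is attained. To see this, scale $v_i$ and $u_{ij}v_iv_j$ to be distributions, and take a minimizing sequence along which these, $\mu$ and all references converge. Their limits are positive on the supports of the corresponding marginals of $\mu$. Restrict each factor to that support. The limiting references then have the required form, and renormalizing them does not increase $\Phi$.

A reference \emph{contains} a pair $e$ if $e\subseteq S$ or $e\in\cE$. Let $\alpha_e$ be the total weight of the references in the table which do not contain $e$. Then $\alpha_e\ge\lambda/T$, and $\alpha_e$ has the same value $\alpha$ for all pairs $e=\{l,0\}$. For a distribution $\rho$ on the coordinates in $e$, let $\cost_e(\rho)=\alpha_eI(\rho)+\kappa D(\rho\|\Pi_e)$. For a link we write $\cost(\rho)=\alpha I(\rho)+\kappa D(\rho\|\pi^2)$.

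\begin{lemma}\label{lem:reweight}
Given a state and a pair $e$, let $\rho=\mu_e$. There is a function $\psi$ on $\supp\rho$ with $\E_\rho\psi+\cost_e(\rho)=0$ such that, for every distribution $\rho'$ on $\supp\rho$, some state with distribution $\mu'=\mu\rho'/\rho$ has potential
\[
\Phi'\le\Phi+\E_{\rho'}\psi+\cost_e(\rho')-\|\mu'-\mu\|^2.
\]
\end{lemma}

\begin{proof}
Write $e=\{i,j\}$, $\ell=\rho'/\rho$, $\ell_i=\rho'_i/\rho_i$ and $\ell_j=\rho_j'/\rho_j$, with $0/0=0$. Multiply $v_i,v_j,u_e$ by $\ell_i,\ell_j,\ell/(\ell_i\ell_j)$, respectively. Multiply $N_Q$ by $\ell$ if $e\subseteq S$, and by $\ell_i$ or $\ell_j$ if $S$ meets $e$ only in $i$ or only in $j$. Then renormalize.

A reference containing $e$ has been multiplied by $\ell$, so $D(\mu'\|Q')=\E_{\mu'}\log(\mu/Q)+\log\E_Q\ell$. Any other reference in the table has been multiplied by $\ell_i\ell_j$. Under it $x_i$ and $x_j$ are independent, so
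\[
D(\mu'\|Q')=\E_{\mu'}\log\frac\mu Q+I(\rho')-\E_{\rho'}\log\frac\rho{\rho_i\rho_j}+\log\E_Q\ell_i+\log\E_Q\ell_j.
\]
Bound each logarithm of an expectation using $\log y\le y-1$. These bounds are affine in $\rho'$ and nonpositive at $\rho'=\rho$. The prices, $D(\mu'\|\Pi)-D(\rho'\|\Pi_e)$ and $\|\mu'-\mu\|^2-\|\mu'\|^2$ are also affine in $\rho'$. Thus $\Phi'\le\Phi+L(\rho')+\cost_e(\rho')-\|\mu'-\mu\|^2$ for an affine $L$ with $L(\rho)+\cost_e(\rho)\le0$. Adding a nonnegative constant to $L$ gives $\psi$.
\end{proof}

A price $\phi$ is \emph{safe} if $\E_{b\sim\nu}\phi(b,a)+\kappa D(\nu\|\pi)>-T$ for every vertex $a$ and every distribution $\nu$ such that $\supp\nu\times\{a\}$ lies in the domain of $\phi$. The chain rule gives $D(\mu\|\Pi)\ge\sum_{l\in J}\E_{x_0}D(\mu(x_l\mid x_0)\|\pi)$. Hence, if all prices are safe, then
\begin{equation}\label{eq:floor}
\Phi\ge-MT-1.
\end{equation}
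The next lemma adds a vertex to the blue clique. We prove it in Section~\ref{sec:ext}.

\begin{lemma}\label{lem:extend}
Consider an optimal state with safe prices and $\Phi\le MT$, in which no link $\mu_{l0}$ with $l\in J$ is $c_l$-blocked. Then an idle coordinate $j$ can be made live, with some label and with price zero, so that there is a state $\mu'$ whose new link $\rho=\mu'_{j0}$ satisfies
\[
\rho=\rho^\top\qquad\text{and}\qquad\Phi'\le\Phi+T/2+\cost(\rho)/2.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:double}]
For each label $c$ we define a two-player game. A position is a pair $(\phi,R)$, where $\phi$ is a price and $R\ge0$ is an integer. If $\phi$ is not safe, the player to move wins at once. Otherwise, provided $R\ge1$, he may choose a $c$-blocked link $\rho$ supported in the domain of $\phi$, and a function $\phi'$ on $\supp\rho$ with
\[
\E_\rho(\phi+\phi')+\cost(\rho)\le0.
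\]
His opponent then moves from $(\phi'^\top,R-1)$. A player who cannot move loses. By induction on $R$, every position is either winning or losing for the player to move.

By Lemma~\ref{lem:glue} and compactness, there is $\delta>0$ such that $\|\mu'-\mu\|^2\ge\delta$ whenever $\mu_{l0}$ and $(\mu'_{l0})^\top$ are both $c$-blocked. Fix $R_0$ sufficiently large in terms of $M,T,\delta$. We run a process which maintains a state and, for every $l\in J$, a losing position $(\phi_l,R_l)$ in the game for $c_l$. In particular, all prices are safe. We start with $J=\emptyset$ and with $\mu$ and all references equal to $\Pi$, so $\Phi\le0$. In each step we pass to an optimal state and distinguish two cases.

\medskip\noindent\emph{Case 1: some link $\rho=\mu_{l0}$ is $c_l$-blocked.} Take $\psi$ from Lemma~\ref{lem:reweight} and put $\phi'=\psi-\phi_l$. After reweighting to any $\rho'$, the potential without the price of $l$ is at most
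\begin{equation}\label{eq:offer}
\Phi+\E_{\rho'}\phi'+\cost(\rho')-\|\mu'-\mu\|^2.
\end{equation}
The pair $(\rho,\phi')$ is a move from a losing position, so $(\phi'^\top,R_l-1)$ is winning. There are two possible reasons.

Suppose first that $\phi'^\top$ is not safe. Then there are $b$ and $\nu$ with $\E_{a\sim\nu}\phi'(b,a)+\kappa D(\nu\|\pi)\le-T$. Reweight to the link $\rho'$ with $x_l=b$ and $x_0\sim\nu$, whose cost is $\kappa D(\nu\|\pi)+\kappa\log(1/\pi(b))$. All references other than $\Pi$ are now supported on $x_l=b$. Making $l$ idle removes its price and the amount $\kappa\log(1/\pi(b))$, so the potential has dropped by at least $T$. We call this a \emph{removal}.

Otherwise there is a move to a losing position. After transposing, it consists of a link $\rho'$ with $\rho'^\top$ being $c_l$-blocked, and a price $\phi''$ on $\supp\rho'$, such that $\E_{\rho'}(\phi'+\phi'')+\cost(\rho')\le0$ and $(\phi'',R_l-2)$ is losing. Reweight to $\rho'$ and give $l$ this position. By \eqref{eq:offer}, the potential drops by at least $\delta$. We call this an \emph{exchange}.

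\medskip\noindent\emph{Case 2: no link is blocked.} Apply Lemma~\ref{lem:extend}, and take $\psi$ from Lemma~\ref{lem:reweight} for the new link $\rho$. Put $\phi'=\psi+\cost(\rho)/2$. Since $\rho$ is symmetric, $\E_\rho\phi'^\top=\E_\rho\phi'=-\cost(\rho)/2$.

If $(\phi'^\top,R_0)$ is losing, give the new coordinate this position. The potential is then at most $\Phi+T/2$. If it is winning, note that \eqref{eq:offer} holds for the new coordinate with $\Phi+T/2$ in place of $\Phi$. Arguing as in Case 1, we either perform a removal or obtain a losing position without further increasing the potential.

\medskip
Suppose that so far there have been $r$ removals, and $r'$ exchanges in Case 1. Then Case 2 has occurred at most $r+M$ times, so
\[
\Phi\le(r+M)T/2-rT-r'\delta=MT/2-rT/2-r'\delta.
\]
Thus the hypothesis $\Phi\le MT$ of Lemma~\ref{lem:extend} always holds. Moreover, by \eqref{eq:floor}, the number of steps is bounded in terms of $M,T,\delta$. As $R_0$ is large, the counters $R_l$ do not run out within that many steps, so another step is always possible. This contradiction shows that $W'$ is sufficient for $(2s,q,\theta)$.
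\end{proof}

\section{Proof of Lemma~\ref{lem:extend}}\label{sec:ext}

We first show that the marginals of an optimal $\mu$ define a regular complex (Claims~\ref{cl:bounds}--\ref{cl:regular}), and that the potential can be read off from this complex (Claim~\ref{cl:Lambda}). We then find many pairs which can replace $x_0$ (Claim~\ref{cl:free}), and build the new state by counting.

Scale $v_i$ and $u_{ij}v_iv_j$ to be distributions, and put
\[
g_{ij}=\frac{\mu_{ij}}{\mu_i\mu_j},\qquad a_i=\frac{v_i}{\mu_i},\qquad a_{ij}=\frac{u_{ij}v_iv_j}{\mu_{ij}}.
\]
Unless stated otherwise, expectations of weights are taken under $\prod_i\mu_i$. For a reference in the table, let $\widetilde Q=\mu_S\prod_{i\notin S}\mu_i\prod_{e\in\cE}g_e$, where $\mu_\emptyset=1$.

We record some consequences of optimality. Optimizing $N_Q$ shows that $Q_1$ and $Q_3$ have marginal $\mu_{[M]}$ on $[M]$. Varying $\mu$ on its support shows that there
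\begin{equation}\label{eq:gibbs}
\sum_Q\omega_Q\log\frac{\mu(x)}{Q(x)}+\sum_{l\in J}\phi_l(x_l,x_0)=\Phi-\|\mu\|^2+2\mu(x)=\Phi+O(1).
\end{equation}
Comparing with any other state $(\nu,(Q'))$ with $\supp\nu\subseteq\supp\mu$, and using \eqref{eq:gibbs}, we get
\begin{equation}\label{eq:compare}
\sum_Q\omega_Q\E_\nu\log(Q'/Q)\le\omega D(\nu\|\mu).
\end{equation}

Finally, \emph{every $g_e$ is $(\xi/T,4w)$-spread}. Indeed, let $e=\{i,j\}$ and $\rho=\mu_e$. By Lemma~\ref{lem:reweight}, the function $\E_{\rho'}\psi+\cost_e(\rho')$ attains its minimum $0$ at $\rho'=\rho$. It differs by an affine function from
\[
(\alpha_e+\kappa)D(\rho'\|\rho)-\alpha_eD(\rho_i'\|\rho_i)-\alpha_eD(\rho'_j\|\rho_j).
\]
Both functions vanish to first order at $\rho$, so they are equal. Letting $\rho'$ be $\rho$ conditioned on a rectangle gives $\rho(A\times B)^{1+\kappa/\alpha_e}\le\rho_i(A)\rho_j(B)$. Spreadness follows because $4w\kappa/\alpha_e\le4T^{-278}$.

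\begin{claim}\label{cl:bounds}
There is a set $\cH\subseteq\supp\mu$ with $\mu(\cH)\ge1-e^{-T/2}$ on which the following bounds hold in absolute value.
\begin{enumerate}
\item[(a)] $\log(\mu/Q_1)$, $\lambda\log g_{l0}$, $\kappa\log(\mu_0/\pi)$ and, for $l\in J$, $\phi_l+\kappa\log(\mu_l/\pi)$ are $\tO(T)$.
\item[(b)] $\log(\mu/Q_2)$ and all $\lambda\log g_e$ are $\tO(T^2)$.
\item[(c)] $\log a_i$, $\log a_e$, $\log(\mu/\prod_i\mu_i)$ and $\log(\mu_{[M]}/\prod_{i\ne0}\mu_i)$ are $\tO(T^{24})$.
\end{enumerate}
\end{claim}

\begin{proof}
A \emph{log-ratio} is a function $\log(\mu_S/\nu)$, where $\nu$ is any distribution on a set $S$ of coordinates. It is below $-T$ with $\mu$-probability at most $e^{-T}$. For $l\in J$, let $Y_l=\phi_l+\kappa\log(\mu(x_l\mid x_0)/\pi(x_l))$. Safety, applied with $\nu$ proportional to $\pi e^{-\phi_l(\cdot,a)/\kappa}$, gives $\E_\mu e^{-Y_l/\kappa}\le e^{T/\kappa}$. So $Y_l<-2T$ with probability at most $e^{-T}$. We have
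\[
\kappa\log\frac\mu\Pi+\sum_l\phi_l=\kappa\log\frac{\mu_0}\pi+\sum_lY_l+\kappa\log\frac\mu{\mu_0\prod_l\mu(x_l\mid x_0)}.
\]
Hence, outside probability $\tO(e^{-T})$, the left side of \eqref{eq:gibbs} is a sum of $\tO(1)$ terms which are each at least $-2T$. As $\Phi\le MT$, every term is $\tO(T)$. In particular, $\log(\mu/Q)=\tO(T/\omega_Q)$ for $Q\ne\Pi$. Now repeat the argument with the following decompositions into log-ratios, where $S$ is empty, a pair or $[M]$:
\begin{align*}
\log\frac\mu{Q_3}&=\log\frac1{a_0}+\log g_{l0}+\log\frac\mu{\mu_{[M]}\,\mu(x_0\mid x_l)},\qquad
\log\frac\mu{Q_e}=\log\frac1{a_e}+\log\frac\mu{\mu_e\prod_{i\notin e}v_i},\\
\log\frac\mu{Q_4}&=\sum_i\log\frac1{a_i}+\log\frac{\mu_S}{\prod_{i\in S}\mu_i}+\log\frac\mu{\mu_S\prod_{i\notin S}\mu_i}.
\end{align*}
Together with $\phi_l+\kappa\log(\mu_l/\pi)=Y_l-\kappa\log g_{l0}$, this gives all the bounds.
\end{proof}

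\begin{claim}\label{cl:refs}
For each $S$ which is a singleton, a pair or $[M]$, there is a subset $\cG_S$ of the projection of $\cH$ to $S$, with $\cG_{ij}\subseteq\cG_i\times\cG_j$, such that the following holds. Let $\cG$ be the event that $x_S\in\cG_S$ for all these $S$.
\begin{enumerate}
\item[(a)] $\mu(\cG)\ge1-T^{-29}$, and $\mu(\cG\mid x_{[M]})\ge1-T^{-29}$ for every $x_{[M]}\in\cG_{[M]}$.
\item[(b)] Every $Q\ne\Pi$ satisfies $Q(x)\le(1+T^{-29})\widetilde Q(x)$ whenever the argument of each factor of $Q$ lies in the corresponding set $\cG_S$.
\end{enumerate}
\end{claim}

\begin{proof}
Obtain $\widehat Q$ from $\widetilde Q$ by restricting each factor to the projection of $\cH$. Let $Q\in\{Q_1,Q_2\}$. The mass of $\widehat Q$ is at least $1-\tO(\xi)$, by Lemma~\ref{lem:nbhd} with $p=T^{26}$ for $Q_1$ and by Lemma~\ref{lem:count}(c) for $Q_2$. If an event $A$ depends only on the argument of one factor, then deleting the other pair weights gives $\widehat Q(A)\le\mu(A)+\tO(\xi)$. Applying this to the complement too, we get
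\begin{equation}\label{eq:tv}
|\widehat Q(A)-\mu(A)|=\tO(\xi).
\end{equation}
On the support of $\widehat Q$ we have
\begin{equation}\label{eq:ratio}
\frac Q{\widehat Q}=\frac{N_Q}{\mu_S}\prod_{i\notin S}a_i\prod_{ij\in\cE}\frac{a_{ij}}{a_ia_j}.
\end{equation}
By Claim~\ref{cl:bounds}, the logarithms of the left side and of all the $a$'s are $\tO(T^{24})$ on $\cH$. So the logarithm of each factor on the right is $\tO(T^{24})$ on the projection of $\cH$. Let $\nu$ be $\mu$ conditioned on $\cH$, and let $Q'$ be the normalization of $\widehat Q$. Then \eqref{eq:tv} gives
\[
\E_\nu\log(Q'/Q)\ge D(Q'\|Q)-\tO(\xi T^{24})\ge-\tO(T^{-176}).
\]

For the other references in the table, $\widehat Q$ has mass at most $1$. Thus on $\cH$ the ratio $Q'/Q$ is at least $\widetilde Q/Q$, which is a product of reciprocals of $a$'s. Every $a\in\{a_i,a_e\}$ occurs in such a product of weight at least $T^{-23}$, and has $\E_\nu a\le1+2e^{-T/2}$. By Jensen's inequality and \eqref{eq:compare}, it follows that $\E_\nu(a-1-\log a)\le T^{-150}$. Hence $|a-1|\le T^{-40}$ outside $\mu$-probability $O(T^{-70})$.

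Let $\cG_i$ and $\cG_{ij}\subseteq\cG_i\times\cG_j$ consist of the points in the projections of $\cH$ where this inequality holds. Let $\cC$ be the event that all singletons and pairs lie in these sets. By \eqref{eq:tv}, its complement has mass $\tO(T^{-70})$ under each of $\mu,\widehat Q_1,\widehat Q_2$. Since $Q_2(\cC)\le1$, equation \eqref{eq:ratio} gives $N_{Q_2}\le1+\tO(T^{-40})$.

Let $\cG_{[M]}$ consist of those $y$ in the projection of $\cH$ for which $\cC\cap\{x_{[M]}=y\}$ has mass at least $(1-T^{-30})\mu_{[M]}(y)$ under both $\mu$ and $\widehat Q_1$. By \eqref{eq:tv} and Markov's inequality, $\mu_{[M]}(\cG_{[M]})\ge1-\tO(T^{-40})$. This proves (a). As $Q_1$ has marginal $\mu_{[M]}$, equation \eqref{eq:ratio} gives $N_{Q_1}\le(1+2T^{-30})\mu_{[M]}$ on $\cG_{[M]}$, and (b) follows.
\end{proof}

We define a complex on $\{0,\dots,M\}$ with measures $\mu_i$ and pair weights $g_e\one_{\cG_e}$. Let $\bar\mu=\mu\one_{\cG\cap\cH}$. For every triple $\tau$, let $f_\tau=\bar\mu_\tau/(\Delta_\tau\prod_{i\in\tau}\mu_i)$ where this ratio lies in $[T^{-2},e^{K_\tau}]$, and let $f_\tau=0$ elsewhere.

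\begin{claim}\label{cl:regular}
One can choose $K_\tau=\tO(T)$ for $0\in\tau$ and $K_\tau=\tO(T^2)$ for $0\notin\tau$ so that $\E[f_\tau\Delta_\tau]\ge1-1/T$. The complex is regular, and \eqref{eq:triple} holds with $e^{-2w}$ as its last term.
\end{claim}

\begin{proof}
The lower truncation removes mass $O(T^{-2})$. The set $A$ where the ratio exceeds $e^{K_\tau}$ has $\E[\Delta_\tau\one_A]\le e^{-K_\tau}$. Let $Q=Q_1$ if $0\in\tau$, and $Q=Q_2$ otherwise. Deleting the pair weights not inside $\tau$ gives $\widetilde Q(A\cap\cG)\le2e^{-K_\tau}+e^{-3w}$. By the previous two claims, $\bar\mu\le e^{\tO(T/\omega_Q)}\widetilde Q$. So a suitable $K_\tau$ makes $\bar\mu(A)\le T^{-2}$, which proves the first assertion.

It remains to prove \eqref{eq:triple}. If it fails for a cylinder $C$ in a box $B$, then
\[
y:=\mu(C\cap\cG)>(1+1/T)\E[\Delta_\tau\one_C]+e^{-T^{18}}\mathbb P[B]+e^{-2w}.
\]
Restrict every factor of every reference by those conditions defining $C\cap\cG$ which depend only on its argument. Let $y_Q$ be the mass of $Q$ that remains, and put $y_\Pi=1$. Apply \eqref{eq:compare} to these references, renormalized, and to $\mu$ conditioned on $C\cap\cG$. It gives $\sum_Q\omega_Q\log(y_Q/y)\ge0$. On the other hand, Claim~\ref{cl:refs} and deletion give the following estimates.
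\begin{itemize}
\item For $Q_2$, and for $Q_1$ if $0\in\tau$, we have $y_Q\le(1+T^{-28})\E[\Delta_\tau\one_C]+e^{-3w}\le e^{-1/(2T)}y$.
\item For $Q_4$ and all $Q_e$, and for $Q_3$ if $0\in\tau$, we have $y_Q\le2\,\mathbb P[B]+e^{-3w}\le3e^{T^{18}}y$.
\item For $Q_1$ and $Q_3$ if $0\notin\tau$, we have $y_Q\le\mu_{[M]}(C\cap\cG_{[M]})\le(1+T^{-28})y$.
\end{itemize}
Therefore the sum is at most $-\frac1{2T^2}+2\lambda(T^{18}+2)+2T^{-28}+2\kappa w<0$, a contradiction.
\end{proof}

Let $G$ be the product of the weights of this complex, and let $\tilde\mu=G\prod_i\mu_i$. Legality can be checked three coordinates at a time, so $\tilde\mu$ is supported on legal tuples. For each reference in the table put $\check Q=G_S\prod_{e\in\cE}g_e\one_{\cG_e}\prod_i\mu_i$, and put $\check\Pi=\Pi$. These measures have mass at most $2$ by Lemma~\ref{lem:count}(a), and after normalization they form a valid list of references. On $\supp\tilde\mu$ define
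\begin{equation}\label{eq:Lambda}
\Lambda=\sum_Q\omega_Q\log\frac{\tilde\mu}{\check Q}+\sum_{l\in J}\phi_l=\sum_\tau\beta_\tau\log f_\tau+\sum_e\beta_e\log g_e+\kappa\log\frac{\mu_0}\pi+\sum_{l\in J}\Big(\phi_l+\kappa\log\frac{\mu_l}\pi\Big).
\end{equation}
The coefficients are nonnegative and depend only on the weights $\omega_Q$. For triples and pairs containing $0$ we have $\beta_\tau\le2$ and $\beta_e\le2\lambda$. For the others, $\beta_\tau\le2/T$ and $\beta_e\le2\lambda/T$. By Claims~\ref{cl:bounds} and~\ref{cl:regular}, every term on the right is $\tO(T)$.

\begin{claim}\label{cl:Lambda}
$\E[G\,|\Lambda-\Phi|]=\tO(1)$.
\end{claim}

\begin{proof}
Suppose that the event $\Lambda<\Phi-z$ has $\tilde\mu$-mass $y>0$. Conditioning $\tilde\mu$ on it and using the references $\check Q$ gives a state of potential at most $\Phi-z+2\log(2/y)$. By optimality, $y\le2e^{-z/2}$, and so $\E[G(\Phi-\Lambda)_+]\le4$. It remains to show that $\E[G(\Lambda-\Phi)]\le\tO(1)$.

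By Lemma~\ref{lem:count}(b) and (c), the marginals of $\tilde\mu$ and $\mu$ on any triple differ by $\tO(1/T)$ in total variation. Also, $\Lambda-\Phi$ is a sum of $\tO(1)$ terms of size $\tO(T)$, each depending on at most three coordinates. So it suffices to find an event of $\mu$-probability $1-\tO(1/T)$ on which $G>0$ and $\Lambda\le\Phi+\tO(1)$.

Let $H$ be the product of the weights containing $0$, and let $\mu^\circ=\mu_{[M]}\mu_0H$. Let $A$ be the set of $x_{[M]}$ with $\E_{x_0}H>2$. Apply Lemma~\ref{lem:count}(b), with $S=[M]$, to the complex consisting of all pairs and the triples containing $0$. It shows that $\E[\one_A\prod_{e\subseteq[M]}g_e\one_{\cG_e}]\le2e^{-T^{17}}$, and a second application gives $\widetilde Q_2(A\cap\cG)\le5e^{-T^{17}}$. Since $\bar\mu\le e^{T^3}\widetilde Q_2$, we get $\mu(A)\le1/T$.

Outside $A$, the measure $\mu^\circ$ has mass at most $2$, and $\tilde\mu$ has mass at most $2$ as well. Hence, with $\mu$-probability $1-\tO(1/T)$, we have $x\in\cG$, $G>0$, $\tilde\mu\le T\mu$ and $\mu^\circ\le T\mu$. The ratio $\tilde\mu/\check Q$ equals $\tilde\mu/\widetilde Q$ if $S=\emptyset$, and $\mu^\circ/\widetilde Q$ if $S=[M]$. By Claim~\ref{cl:refs}(b), on this event $\tilde\mu/\check Q\le2T\mu/Q$ for every reference. Now \eqref{eq:gibbs} gives $\Lambda\le\Phi+O(\log T)$.
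\end{proof}

Call a pair $aa'$ with label $c$ \emph{free} if $\red_{\mu_{l0}}(a,a')<1-\gamma$ for all $l\in J$ with $c_l=c$. Call a distribution $\nu$ on $\cG_0$ \emph{open} if $\nu\le4e^W\mu_0$ and the free pairs have $\nu^2$-measure at least $\theta/2$. The next claim is where we use the induction hypothesis.

\begin{claim}\label{cl:free}
Some convex combination $\sum_kp_k\nu_k$ of open distributions is at most $4\mu_0$.
\end{claim}

\begin{proof}
Among the nonnegative combinations of open distributions which are at most $\mu_0$, take one of largest mass. We are done if this mass is at least $1/4$, so suppose not. Let $X$ be the set of vertices in $\cG_0$ where the combination is strictly below $\mu_0$. Then $\mu_0(X)\ge2/3$, and no open distribution is supported on $X$.

Define a new labeling by giving each labeled pair which is not free an index $l\in J$ witnessing this. It uses at most $qn$ labels. Let $X'\subseteq X$ have $\mu_0(X')\ge1/4$, and let $\pi'$ be $\mu_0$ conditioned on $X'$. By Claim~\ref{cl:bounds}(a),
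\begin{equation}\label{eq:height}
\mu_0\le e^{\tO(T^{601})W}\pi\quad\text{on }\cG_0.
\end{equation}
So every distribution $\nu\le e^W\pi'$ is at most $e^{W'}\pi$, and gives measure at least $\theta$ to the originally labeled pairs. As $\nu$ is not open, it gives measure at least $\theta/2$ to the newly labeled ones. Since $W$ is sufficient for $(s,qn,\theta/2)$, the $s$-tuples in $X'$ which are good for the new labeling have $\mu_0^s$-measure at least $4^{-s}e^{-W}$.

Now take a measure $\cA'\le4^se^W\mu_0^s$ of largest mass on such tuples in $X$, subject to $\sum_i\cA'_i\le\mu_0$. Suppose its mass is less than $1/(4s)$. Then the last inequality is strict on a set $X'\subseteq X$ with $\mu_0(X')\ge1/4$. By maximality, $\cA'$ attains its upper bound on all good tuples in $X'$, so its mass is at least $1$, which is absurd.

Thus the tuples with some new label $l$ have $\cA'$-mass at least $1/(4sM)\ge1/d$. Let $\cA$ be $\cA'$ conditioned on them. By \eqref{eq:height}, it satisfies the requirements of Definition~\ref{def:blocked} for $\rho=\mu_{l0}$ and $c=c_l$. This link is spread and has $\E g^*\ge\mu(\cH)$. So it is $c_l$-blocked, contrary to our assumption.
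\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extend}]
Let $t=d^8$. For each $\nu_k$ from Claim~\ref{cl:free}, blow up the complex as follows. Take $t$ copies of every $l\in[M]$, and two copies of $0$, with variables $a,a'$ and measure $\nu_k$. Pairs and triples of copies of distinct coordinates inherit their weights. All other pairs get weight $1$, and no other triple is weighted. Since $\nu_k\le4e^W\mu_0$, the change of measure multiplies the error terms $e^{-4w}$ and $e^{-2w}$ by at most $4e^W$. So the blow-up is regular.

Let $\Omega$ be the mixture, with coefficients $p_k$, of the weighted measures of these blow-ups. For a pair or triple containing $0$, the conditional mean of $g_e\one_{\cG_e}$ or $f_\tau\Delta_\tau$ given $x_0$ is at most $1$, and its $\mu_0$-average is at least $1-1/T$. Its average under $\sum_kp_k\nu_k$ is therefore at least $1-4/T$. By Lemma~\ref{lem:count}(c), averaged over $k$, the mass of $\Omega$ is at least $1-\tO(1/T)$. We discard three kinds of outcomes, bounding each by Lemma~\ref{lem:count}(b).

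First, the outcomes in which $aa'$ is not free have mass at most $1-\theta/2+\tO(1/T)$.

Second, fix $l\in J$. The outcomes in which $aa'$ is free, has label $c_l$, and forms a red triple with all $t$ copies of $x_l$ have mass at most $2(1-\gamma)^t+e^{-T^{17}}$. Summed over $l$, this is at most $\theta/10$.

Third, let a \emph{transversal} $y$ be a choice of one copy of each $l\in[M]$. For a fixed transversal, Claim~\ref{cl:Lambda} gives $\int|\Lambda(y,a)-\Phi|\,d\Omega=\tO(1)$, and likewise for $a'$. Only $\tO(1)$ transversals use the first copy in all but at most three coordinates. After discarding mass $\theta/10$, we may assume that $|\Lambda-\Phi|=\tO(1)$ for all of these, with both $a$ and $a'$. The same then holds for \emph{every} transversal $y$. Indeed, let $y^U$ agree with $y$ on $U$ and use the first copies elsewhere. Each term of $\Lambda$ involves at most three coordinates, so inclusion-exclusion gives
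\[
\Lambda(y,a)-\Phi=\sum_{|U'|\le3}\ \sum_{U\subseteq U'}(-1)^{|U'\setminus U|}\big(\Lambda(y^U,a)-\Phi\big).
\]

Mass at least $\theta/4$ remains. Let $\cY_c$ be the set of $(y,a,a')$ such that $aa'$ has label $c$, the triple $y_laa'$ is blue for all $l\in J$ with $c_l=c$, and both $\Lambda(y,a)$ and $\Lambda(y,a')$ obey the bound just obtained. Each remaining outcome has a transversal in some $\cY_c$. Take a union bound over the $qt^M$ choices of label and transversal, and apply Lemma~\ref{lem:count}(b) once more. We find $k$ and $c$ such that $\cY_c$ has mass at least $\theta/(10qt^M)=e^{-\tO(1)}$ in the complex on $(y,a,a')$. Let $\mu'$ be the weighted measure of this complex, conditioned on $\cY_c$. It is symmetric in $a$ and $a'$.

Choose an idle coordinate $j$ and drop it from the complex. Its nonzero weights lie in $[T^{-2},1]$, so this changes all logarithms by $\tO(1)$. Now put $x_0=a$, $x_j=a'$ and $c_j=c$. Then $\mu'$ is supported on legal tuples, and is at most $e^{\tO(1)}$ times the weighted measure of a regular complex on $\{0,\dots,M\}$. Use the references $\check Q$ of this new complex. We obtain $\Phi'\le\E_{\mu'}\Lambda'+\tO(1)$, where $\Lambda'$ is \eqref{eq:Lambda} for the new complex, with $\phi_j=0$.

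It remains to compare $\Lambda'$ with $\Lambda(y,a)$. Replacing $\mu_0$ by $\nu_k$ adds at most $\kappa(W+2)\le1$. The nontrivial weights containing $j$ are copies of weights containing $0$, but their coefficients are now at most $2/T$ for triples and $2\lambda/T$ for pairs. By Claims~\ref{cl:bounds}(a) and~\ref{cl:regular}, they contribute $\tO(1)$. The only other new term is $\kappa\log(\nu_k(x_j)/\pi(x_j))$. With $\rho=\mu'_{j0}$, its mean is at most $\kappa D(\rho_1\|\pi)$, and this is at most $\cost(\rho)/2$ because $\rho$ is symmetric. Therefore
\[
\Phi'\le\Phi+\tO(1)+\cost(\rho)/2\le\Phi+T/2+\cost(\rho)/2.\qedhere
\]
\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} places $\log\log r_3(n;2)$ between $\Omega(\log n)$ and $O(\log^3n)$. We have not been able to decide whether $r_3(n;2)\le2^{n^{O(1)}}$. Such a bound would give $\tw_k(\Theta(\log m))$ as the largest two-color Ramsey number of a $k$-uniform hypergraph with $m$ edges. Our two extra logarithms have separate sources: the red clique is doubled $\log n$ times, and the number of labels is multiplied by $n$ each time.

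The tower height for three colors also remains open. Here Conlon, Fox and Sudakov \cite{CFS10} proved that $r_3(n;3)\ge2^{n^{c\log n}}$. In our proof, a link along which the blue clique cannot be extended is almost entirely red, so Lemma~\ref{lem:glue} needs only a union bound. With a third color, such a link may be a mixture of the two other colors. It would be interesting to know whether $r_3(n;3)$ is nevertheless at most exponential in a quasipolynomial function of $n$.

\end{document}
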